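\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Sc}{\mathbb S^1}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\nm}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{que}{Question}
\title{The exact complexity of conjugacy for circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Herman and Yoccoz, a Diophantine rotation number determines a smooth circle diffeomorphism up to smooth conjugacy. For Liouville rotation numbers, Kunde showed that no numerical Borel invariant is complete. We determine which invariants are needed instead. For every Liouville rotation number, $C^1$ conjugacy is Borel bireducible with the coset relation of the Banach space $(\bigoplus_n\ell^\infty_n)_{\ell^1}$, while H\"older conjugacy and $C^s$ conjugacy for non-integer $s>1$ are universal $K_\sigma$ equivalence relations. The $C^1$ upper bound comes from explicit invariants, which also decide measure-theoretic isomorphism. We further prove that $C^\infty$ conjugacy is Borel for a generic rotation number, and that real-analytic conjugacy is either trivial or not classifiable by any Polish group action.
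\end{abstract}

\section{Introduction}

To classify a family of dynamical systems is to attach to each member an invariant that determines its conjugacy class. The model example is the circle. By Poincar\'e and Denjoy, a $C^2$ diffeomorphism with irrational rotation number $\alpha$ is topologically conjugate to the rotation $R_\alpha$. By Herman \cite{He} and Yoccoz \cite{Y1}, the conjugacy is $C^\infty$ if the map is $C^\infty$ and $\alpha$ is Diophantine.

For Liouville $\alpha$ this fails. Answering a question of Foreman \cite{Fo}, Kunde \cite{Ku} proved that no Borel function with real values is then a complete invariant, in any regularity between H\"older and $C^\infty$. He reduced the relation $E_0$ of eventual agreement of binary sequences to conjugacy, and asked whether smooth conjugacy is turbulent and whether it is complete analytic. Behind these questions lies the problem of finding the actual position of conjugacy in the hierarchy of Borel reducibility. We solve this problem for $C^1$ conjugacy, for H\"older conjugacy, and for every non-integer regularity above $1$.

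Let $\cH^k_\alpha$ be the space of orientation-preserving $C^k$ circle diffeomorphisms with rotation number $\alpha$. Consider the equivalence relations
\begin{align*}
x\,E_\Sigma\,y&\iff \sum_n\|x_n-y_n\|_\infty<\infty &&\text{on }\prod_n[0,1]^n,\\
x\,E_{K_\sigma}\,y&\iff \sup_n|x_n-y_n|<\infty &&\text{on }\prod_n\{0,\dots,n\}.
\end{align*}
The first is one of the $\ell^1$-like relations studied in \cite{Di}. It is the coset relation of $(\bigoplus_n\ell^\infty_n)_{\ell^1}$, restricted to a cube. The second is universal among $K_\sigma$ equivalence relations \cite{Ro}.

\begin{maintheorem}\label{A}
Let $\alpha$ be a Liouville number. On $\cH^\infty_\alpha$:
\begin{enumerate}
\item $C^1$ conjugacy is Borel bireducible with $E_\Sigma$;
\item conjugacy by bi-H\"older homeomorphisms, and $C^s$ conjugacy for each non-integer $s>1$, are Borel bireducible with $E_{K_\sigma}$.
\end{enumerate}
\end{maintheorem}

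So the complexity is the same for all Liouville numbers, and it is not monotone in the regularity. The $C^1$ problem is classified by the action of an abelian Polish group. The problems in (2), on either side of it, are not classified by any Polish group action.

The upper bound in (1) rests on explicit invariants. Write $f=H_fR_\alpha H_f^{-1}$ with $H_f(0)=0$. Let $p_n/q_n$ be the convergents of $\alpha$ and $\delta_n=|q_n\alpha-p_n|$. Put
\begin{equation}\label{prof}
L_n^f(\theta)=\log\frac{|H_f([\theta,\theta+\delta_n])|}{\delta_n},\qquad
P_n^f(s)=\frac1{q_n}\sum_{k=0}^{q_n-1}(L_n^f-L_{n-1}^f)\Big(\frac{s+k}{q_n}\Big).
\end{equation}
We call the continuous function $P_n^f$ on the circle the $n$-th \emph{profile} of $f$. With $\osc=\max-\min$ and $\pi_P=e^P/\int e^P$, we compare profiles by the pseudometrics
\[
\varrho_\infty(P,P')=\min_s\osc\big(P-P'(\cdot+s)\big),\qquad
\varrho_2(P,P')=\min_s\big\|\sqrt{\pi_P}-\sqrt{\pi_{P'}}(\cdot+s)\big\|_{L^2}.
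\]

\begin{maintheorem}\label{B}
Let $\alpha$ be irrational and $f,g\in\cH^3_\alpha$.
\begin{enumerate}
\item $f$ and $g$ are $C^1$-conjugate if and only if $\sum_n\varrho_\infty(P_n^f,P_n^g)<\infty$.
\item $f$ and $g$ are isomorphic as nonsingular transformations of Lebesgue measure if and only if $\sum_n\varrho_2(P_n^f,P_n^g)^2<\infty$.
\end{enumerate}
\end{maintheorem}

In particular, measure-theoretic isomorphism is Borel on $\cH^\infty_\alpha$. For area-preserving diffeomorphisms of the torus it is not Borel, by a theorem of Foreman and Weiss \cite{FW}.

Our next two results concern the highest regularities. The first gives a negative answer to Kunde's second question when the rotation number is fixed and generic. Recall that a generic number is Liouville.

\begin{maintheorem}\label{C}
For $\alpha$ in a dense $G_\delta$ set, two elements of $\cH^\infty_\alpha$ are $C^\infty$-conjugate as soon as they are $C^r$-conjugate for all finite $r$. For these $\alpha$, $C^\infty$ conjugacy on $\cH^\infty_\alpha$ is an $F_{\sigma\delta}$ relation.
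\end{maintheorem}

Yoccoz \cite{Y3} found an arithmetic condition $(\mathrm H)$ that holds exactly when every element of $\cH^\omega_\alpha$ is analytically conjugate to $R_\alpha$. Let $E_1$ be eventual agreement of sequences of points of $\{0,1\}^\N$.

\begin{maintheorem}\label{D}
Let $\alpha$ be irrational, and suppose that $f\in\cH^\omega_\alpha$ is not analytically linearizable. Then $E_1$ reduces continuously to analytic conjugacy on the set of analytic diffeomorphisms that are $C^\infty$-conjugate to $f$. Hence analytic conjugacy on $\cH^\omega_\alpha$ has one class if $\alpha$ satisfies $(\mathrm H)$, and otherwise is not Borel reducible to the orbit relation of any Polish group action.
\end{maintheorem}

Section \ref{rank} extends Theorem \ref{A} to $\mathbb Z^d$ actions.

Several ingredients are borrowed. The distortion estimate in Lemma \ref{dist} and its proof are due to Yoccoz \cite{Y1}. When $g$ is a rotation, Theorem \ref{B} is related to the linearization criteria of Herman \cite{He} and of Katznelson and Ornstein \cite{KO}. Part (2) adapts Kakutani's theorem on product measures \cite{Ka}, and Katznelson \cite{Kz} related circle diffeomorphisms to product measures up to orbit equivalence. Yoccoz's memoir \cite{Y2} treats differentiable conjugacy for Liouville rotation numbers, as well as the closure of the iterates in the centralizer, which we use for Theorem \ref{C}. We have not been able to compare Theorem \ref{B}(1) with that memoir in detail, and the two may overlap. We prove it in full, in the form that Theorem \ref{A} requires.

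The lower bounds in Theorem \ref{A} use, as in \cite{Ku}, the Anosov--Katok method \cite{AK} in the quantitative form of \cite{FS}. Theorem \ref{D} uses P\'erez-Marco's invariant continua \cite{PM}. Its closest predecessor is the work of Biswas \cite{Bi}, who deformed holomorphic germs quasiconformally along a sequence of repelling cycles. Our construction needs no periodic orbits.

We do not determine the exact complexity in the remaining regularities.

\begin{que}
What is the exact complexity of $C^r$ conjugacy for $r=2,3,\dots,\infty,\omega$, and how does it depend on $\alpha$?
\end{que}

\section{Preliminaries}

\subsection{Diffeomorphisms of the circle}

Let $\Sc=\mathbb R/\mathbb Z$, and let $\cH^k$ be the group of its orientation-preserving $C^k$ diffeomorphisms. All conjugacies preserve orientation. We write $\nm h_k$ for the larger of the $C^k$ norms of $h$ and $h^{-1}$, and $d_k$ for the $C^k$ distance of two maps and their inverses. The notation $A\asymp B$ means that $A/B$ and $B/A$ are bounded. Implied constants never depend on $n$ or on points of the circle.

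We use the following facts from \cite{He,KH}. Let $\alpha$ be irrational. Each $f\in\cH^2_\alpha$ is minimal and is ergodic for Lebesgue measure. The map $H_f$ depends continuously on $f$, since its inverse is the distribution function of the unique invariant probability measure. If $f=HR_\alpha H^{-1}$ and $g=H'R_\alpha H'^{-1}$, the conjugacies from $f$ to $g$ are exactly the maps
\begin{equation}\label{Gt}
G_t=H'R_tH^{-1},\qquad t\in\Sc .
\end{equation}
In particular, the centralizer of $f$ is abelian.

\begin{lemma}\label{GH}
A bi-Lipschitz conjugacy $G$ between $f,g\in\cH^2_\alpha$ is a $C^1$ diffeomorphism.
\end{lemma}

\begin{proof}
This argument is classical. The bounded function $u=\log DG$ satisfies $u\circ f-u=\log Dg\circ G-\log Df$ almost everywhere. The right side is continuous, so its Birkhoff sums are bounded everywhere. By the Gottschalk--Hedlund theorem the equation has a continuous solution. By ergodicity this solution differs from $u$ by a constant almost everywhere.
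\end{proof}

The convergents satisfy $q_{n+2}\ge2q_n$, $\delta_n\ge2\delta_{n+2}$ and $\frac1{2q_{n+1}}<\delta_n<\frac1{q_{n+1}}$. If $I$ is an arc of length $\delta_n$, the arcs $I+j\alpha$ have disjoint interiors for $0\le j<q_{n+1}$, and they cover $\Sc$ for $0\le j<2q_{n+1}$. Denjoy's inequality states that $|\log Df^{q_n}|\le\operatorname{Var}\log Df$.

\subsection{Tools from descriptive set theory}

A \emph{reduction} of an equivalence relation $E$ to another one $F$ is a map $\Psi$ with $xEy\iff\Psi(x)F\Psi(y)$. Two relations are \emph{Borel bireducible} if each has a Borel reduction to the other. We quote two theorems.
\begin{itemize}
\item Every $K_\sigma$ equivalence relation on a Polish space is Borel reducible to $E_{K_\sigma}$ (Rosendal \cite{Ro}). This applies to $E_1$ and $E_\Sigma$.
\item $E_1$ is not Borel reducible to the orbit relation of any Borel action of a Polish group (Kechris and Louveau \cite{KL}).
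\end{itemize}

\begin{lemma}\label{sum}
For finite pseudometric spaces $(X_n,\varrho_n)$, the relation $\sum_n\varrho_n(x_n,y_n)<\infty$ on $\prod X_n$ is Borel reducible to $E_\Sigma$. Conversely, $E_\Sigma$ is Borel reducible to such a relation with metric spaces of diameter at most $1$.
\end{lemma}

\begin{proof}
Replacing $\varrho_n$ by $\min(\varrho_n,1)$ does not change the relation. Then $x\mapsto(\varrho_n(x,z))_{z\in X_n}$, padded with zeros, maps $X_n$ isometrically into $[0,1]^{m_n}$ for any $m_n\ge|X_n|$. Take $m_n$ strictly increasing and put $0$ in all other factors. For the converse, round the $n$-th coordinate to a grid of mesh $2^{-n}$.
\end{proof}

\section{Strategy of proof}\label{strategy}

Theorem \ref{A} follows from Theorem \ref{B}, proved in Section \ref{inv}, and from the next proposition, proved in Section \ref{red}. Let $\cD$ denote the group of bi-H\"older homeomorphisms or one of the groups $\cH^s$ with $s>1$ not an integer.

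\begin{prop}\label{main}
Let $\alpha$ be a Liouville number.
\begin{enumerate}
\item[(a)] Let $(X_n,\varrho_n)$ be finite metric spaces of diameter at most $1$. There is a continuous map $x\mapsto T^x$ from $\prod X_n$ to $\cH^\infty_\alpha$ such that $T^x$ and $T^y$ are $C^1$-conjugate if and only if $\sum\varrho_n(x_n,y_n)<\infty$.
\item[(b)] There is a continuous reduction of $E_{K_\sigma}$ to $\cD$-conjugacy on $\cH^\infty_\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{A}]
Proposition \ref{main} and Lemma \ref{sum} give the lower bounds.

For the upper bound in (1), note that $f\mapsto P_n^f$ is continuous on $\cH^2_\alpha$. Hence $\{P_n^f:f\in\cH^\infty_\alpha,\ \nm f_3\le n\}$ is relatively compact in $C(\Sc)$. Choose a finite nonempty set $X_n\subset C(\Sc)$ that approximates it within $2^{-n}$. Let $x_n(f)$ be the first element of $X_n$ closest to $P_n^f$. This is a Borel function of $f$, and for each $f$ we have $\|x_n(f)-P_n^f\|_\infty\le2^{-n}$ for all large $n$. By Theorem \ref{B}, $f$ and $g$ are $C^1$-conjugate if and only if $\sum\varrho_\infty(x_n(f),x_n(g))<\infty$. Now apply Lemma \ref{sum}.

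For (2), the Arzel\`a--Ascoli theorem shows that $\cD$ is an increasing union of compact subsets $\cD_k$ of $\cH^0$. The set $W_k$ of $k$-bi-Lipschitz elements of $\cH^0$ is also compact. So the sets
\[
\{(f,g)\in W_k\times W_k: Gf=gG\text{ for some }G\in\cD_k\}
\]
are compact, and their union is $\cD$-conjugacy on $\bigcup W_k\supset\cH^\infty_\alpha$. Embed $\cH^0$ in the Hilbert cube and add the diagonal to this relation. The result is a $K_\sigma$ equivalence relation, and Rosendal's theorem applies.
\end{proof}

\section{Construction of the invariants}\label{inv}

\subsection{Expansions}

Let $H\in\cH^0$, and let $\nu$ be the measure with $\nu(I)=|H(I)|$. Let $(q_n)$ be any nondecreasing sequence of positive integers with $q_{n+2}\ge2q_n$. An \emph{expansion} of $H$ along $(q_n)$ consists of continuous functions $L_n,P_n$ on $\Sc$ such that, for some $\kappa<1$ and all large $n$,
\begin{enumerate}
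\item[(E1)] $L_n(\theta)=L_{n-1}(\theta)+P_n(q_n\theta)+O(\kappa^n)$;
\item[(E2)] $L_n(\theta)=L_n(\theta')+O(\kappa^n)$ whenever $|\theta-\theta'|\le4/q_{n+1}$;
\item[(E3)] $e^{L_n(\theta)}\asymp q_{n+1}\,\nu([\theta,\theta+4/q_{n+1}])$.
\end{enumerate}
Thus the logarithmic density of $\nu$ is a series in which each partial sum is almost constant over a period of the next term. We show that every $C^3$ diffeomorphism has this structure.

Fix $f\in\cH^3_\alpha$ and let $H=H_f$. Write $J^n_\theta=H([\theta,\theta+\delta_n])$, $\lambda_n(\theta)=|J^n_\theta|$ and $M_n=\max\lambda_n$.

\begin{lemma}[Yoccoz]\label{dist}
There is $\kappa<1$ such that, for $0\le j\le2q_{n+1}$, the oscillation of $\log Df^j$ on each $J^n_\theta$ is $O(\kappa^n)$. Moreover, $\log Df^{q_n}=O(\kappa^n)$.
\end{lemma}

\begin{proof}
Let $V=\operatorname{Var}\log Df$. Denjoy's inequality gives $\lambda_n(\theta')\asymp\lambda_n(\theta)$ for $|\theta-\theta'|\le\delta_n$. It also gives $\lambda_n\ge(1+e^{-V})\lambda_{n+2}$, so that $M_n^{1/2}=O(\kappa^n)$ for some $\kappa<1$.

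Let $j\le4q_{n+1}$. The intervals $f^i(J^n_\theta)$ with $i<j$ overlap at most four times, so $Df^j\asymp\lambda_n(\theta+j\alpha)/\lambda_n(\theta)$ on $J^n_\theta$. The chain rule for the Schwarzian derivative yields
\[
|Sf^j(H\theta)|\le\|Sf\|_\infty\sum_{i<j}Df^i(H\theta)^2\le CM_n/\lambda_n(\theta)^2 .
\]
Put $N_j=D\log Df^j$, so that $Sf^j=DN_j-\frac12N_j^2$. Let $\lambda_n$ be minimal at $\theta_*$. Evaluating at a maximum point of $|N_j|$, we get $\|N_j\|_\infty\le CM_n^{1/2}/\lambda_n(\theta_*)$.

Any $\theta$ equals $\theta'+i\alpha$ with $\theta'\in[\theta_*,\theta_*+\delta_n]$ and $0\le i<2q_{n+1}$. For $j\le2q_{n+1}$ we have
\[
N_j(H\theta)\,Df^i(H\theta')=N_{i+j}(H\theta')-N_i(H\theta'),\qquad Df^i(H\theta')\asymp\lambda_n(\theta)/\lambda_n(\theta_*).
\]
Hence $|N_j(H\theta)|\le CM_n^{1/2}/\lambda_n(\theta)$. Integration over $J^n_\theta$ proves the first claim.

Choose $\theta_0$ with $Df^{q_n}(H\theta_0)=1$. Every point has the form $f^i(y)$ with $y\in J^n_{\theta_0}$ and $0\le i<2q_{n+1}$, and
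\[
\log Df^{q_n}(f^iy)=\log Df^{q_n}(y)+\big[\log Df^i(f^{q_n}y)-\log Df^i(y)\big].
\]
Both terms are $O(\kappa^n)$ by the first claim.
\end{proof}

\begin{prop}\label{exp}
The functions \eqref{prof} form an expansion of $H_f$ along the denominators of the convergents.
\end{prop}

\begin{proof}
For $\theta\le\theta'\le\theta+\delta_n$, the interval $H([\theta+\delta_n,\theta'+\delta_n])$ is the image of $H([\theta,\theta'])$ under $f^{\pm q_n}$. Lemma \ref{dist} therefore gives $\lambda_n(\theta')-\lambda_n(\theta)=O(\kappa^n)\lambda_n(\theta)$. Since $4\delta_n<4/q_{n+1}<8\delta_n$, this proves (E2) and (E3).

Let $w_n=L_n-L_{n-1}$ and $0\le j<q_n$. By the mean value theorem, $L_n(\theta+j\alpha)-L_n(\theta)$ and $L_{n-1}(\theta+j\alpha)-L_{n-1}(\theta)$ are both values of $\log Df^j$ on $J^{n-1}_\theta$. Hence $w_n(\theta+j\alpha)=w_n(\theta)+O(\kappa^n)$. As $|j\alpha-jp_n/q_n|\le\delta_n$, property (E2) lets us replace $j\alpha$ by $jp_n/q_n$. These numbers run through all multiples of $1/q_n$ modulo $1$. Averaging over $j$ gives (E1).
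\end{proof}

\subsection{Independence of the scales}

By \eqref{Gt}, a single parameter $t$ has to serve all scales at once. The next lemma shows that it can nevertheless be chosen at each scale separately.

\begin{lemma}\label{dec}
Let $\Lambda_n$ and $c_n$ be nonnegative continuous functions on $\Sc$. Assume that
\[
\Lambda_n(t)=\Lambda_{n-1}(t)+c_n(q_nt)+O(\kappa^n),
\]
and that $\Lambda_n(t)=\Lambda_n(t')+O(\kappa^n)$ for $|t-t'|\le2/q_{n+1}$. Then $\sup_n\Lambda_n(t)<\infty$ for some $t$ if and only if $\sum_n\min c_n<\infty$.
\end{lemma}

\begin{proof}
Necessity follows by summing the recursion. Conversely, choose $t_n$ inductively so that $q_nt_n$ minimizes $c_n$ and $|t_n-t_{n-1}|\le1/(2q_n)$. Then
\[
\Lambda_n(t_n)=\Lambda_{n-1}(t_{n-1})+\min c_n+O(\kappa^n),
\]
so $\Lambda_n(t_n)$ is bounded. The limit $t$ of $(t_n)$ satisfies $|t-t_n|\le\sum_{k>n}1/(2q_k)\le2/q_{n+1}$. Hence $\Lambda_n(t)$ is bounded too.
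\end{proof}

\begin{prop}\label{lip}
Let $H,H'$ have expansions $(L_n,P_n)$ and $(L_n',P_n')$ along the same sequence. Then $H'R_tH^{-1}$ is bi-Lipschitz for some $t$ if and only if $\sum_n\varrho_\infty(P_n,P_n')<\infty$.
\end{prop}

\begin{proof}
Put $D_n^t=L_n-L_n'(\cdot+t)$. The map $H'R_tH^{-1}$ is bi-Lipschitz if and only if $\nu(I)\asymp\nu'(I+t)$ for all arcs $I$. It suffices to test arcs of the lengths $4/q_{n+1}$, because every arc is exhausted by disjoint unions of these. By (E3), the condition thus says that $\sup_n\|D_n^t\|_\infty<\infty$. Also by (E3), $\int e^{L_n}\asymp1\asymp\int e^{L_n'}$. So the condition is equivalent to boundedness of $\Lambda_n(t)=\osc D_n^t$.

By (E1),
\[
D_n^t(\theta)=D_{n-1}^t(\theta)+P_n(q_n\theta)-P_n'(q_n\theta+q_nt)+O(\kappa^n).
\]
On an arc of length $1/q_n$, the function $D^t_{n-1}$ is constant up to $O(\kappa^n)$ by (E2), while the difference of profiles takes all of its values. Therefore the maxima add up to an error $O(\kappa^n)$, and so do the minima. This is the recursion of Lemma \ref{dec} with $c_n(s)=\osc(P_n-P_n'(\cdot+s))$. The other hypothesis of that lemma follows from (E2).
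\end{proof}

Propositions \ref{exp} and \ref{lip}, together with \eqref{Gt} and Lemma \ref{GH}, prove Theorem \ref{B}(1).

\subsection{Absolutely continuous and singular conjugacies}

\begin{proof}[Proof of Theorem \ref{B}(2)]
If $\Phi$ is a nonsingular isomorphism from $f$ to $g$, then $H_g^{-1}\Phi-H_f^{-1}$ is $f$-invariant, hence almost everywhere equal to a constant $t$. So $\Phi=G_t$ almost everywhere. Let $\nu(I)=|H_f(I)|$ and $\nu_t'(I)=|H_g(I+t)|$. The map $G_t$ is a nonsingular isomorphism exactly when $\nu$ and $\nu_t'$ are equivalent. Both measures are quasi-invariant and ergodic under $R_\alpha$, so they are either equivalent or mutually singular.

The functions $e^{L_n^f}$ and $e^{L_n^g(\cdot+t)}$ are probability densities converging weakly to $\nu$ and $\nu'_t$. Set
\[
A_n(t)=\int\exp\tfrac12\big(L_n^f(\theta)+L_n^g(\theta+t)\big)\,d\theta\in(0,1].
\]
The Cauchy--Schwarz inequality on each arc $[\theta,\theta+\delta_n]$ gives $A_n(t)\ge\int\sqrt{d\nu\,d\nu_t'}$. This is positive if the measures are equivalent. If they are singular, then for each $\eta>0$ there is a continuous $\varphi:\Sc\to[0,1]$ with $\int\varphi\,d\nu<\eta$ and $\int(1-\varphi)\,d\nu'_t<\eta$. Splitting the integral by $\varphi$ and $1-\varphi$ and using Cauchy--Schwarz gives $\limsup A_n(t)\le2\sqrt\eta$. Thus the measures are equivalent if and only if $\Lambda_n(t)=-\log A_n(t)$ is bounded.

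Integrate over arcs of length $1/q_n$, using (E1) and (E2). This gives
\[
A_n(t)=e^{O(\kappa^n)}A_{n-1}(t)\int\exp\tfrac12\big(P_n^f+P_n^g(\cdot+q_nt)\big).
\]
The case $f=g$, $t=0$ shows that $\int e^{P_n^f}=e^{O(\kappa^n)}$, and likewise for $g$. So Lemma \ref{dec} applies with
\[
c_n(s)=-\log\int\big(\pi_{P_n^f}\,\pi_{P_n^g}(\cdot+s)\big)^{1/2}.
\]
Finally, $\min c_n=-\log\big(1-\frac12\varrho_2(P_n^f,P_n^g)^2\big)$.
\end{proof}

\section{Construction of the reductions}\label{red}

\subsection{Convergence}

Let $\alpha$ be Liouville and let $X_n$ be finite sets. For $x\in X_n$ and all large integers $Q$, suppose that we have $h_{n,x,Q}\in\cH^\infty$ such that:
\begin{itemize}
\item $h_{n,x,Q}$ commutes with $R_{1/Q}$ and moves points by at most $1/Q$;
\item for fixed $n$ and $k$, the norm $\nm{h_{n,x,Q}}_k$ grows at most polynomially in $Q$.
\end{itemize}
Given $Q_1,Q_2,\dots$ and $x\in\prod X_n$, put $h_n^x=h_{n,x_n,Q_n}$ and $H_n^x=h_1^x\circ\dots\circ h_n^x$, with $H_0^x=\id$.

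\begin{lemma}\label{conv}
The $Q_n$ can be chosen inductively, each exceeding any bound that depends on its predecessors, so that the following holds. For every $x$, the maps $H_n^x$ converge uniformly to a homeomorphism $H^x$, the map $T^x=H^xR_\alpha(H^x)^{-1}$ belongs to $\cH^\infty_\alpha$, and $x\mapsto T^x$ is continuous.
\end{lemma}

\begin{proof}
We omit $x$ and write $T_n=H_nR_\alpha H_n^{-1}$. For an integer $p$, the maps $H_n$ and $H_{n-1}$ conjugate $R_{p/Q_n}$ to the same diffeomorphism. By the chain rule and the mean value theorem, $d_n(hR_ah^{-1},hR_bh^{-1})$ is at most $|a-b|$ times a polynomial in $\nm h_{n+1}$. Hence
\[
d_n(T_n,T_{n-1})\le CQ_n^N|\alpha-p/Q_n|,
\]
with $C$ and $N$ independent of $Q_n$ and $x$. Since $\alpha$ is Liouville, the right side is below $2^{-n}$ for arbitrarily large choices of $Q_n$. For large $Q_n$ we also have $d_0(H_n,H_{n-1})\le2^{-n}$. All limits therefore exist, uniformly in $x$. Continuity follows because $T_n$ depends only on $x_1,\dots,x_n$.
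\end{proof}

We always take $Q_{n+1}\ge8(n+1)Q_n$, and so large that for every $x$
\begin{equation}\label{big}
|\log DH_n^x|\le\tfrac1{10}\log Q_{n+1},\qquad
\osc_I\log DH_n^x\le2^{-n}\ \text{ if }|I|\le8/Q_{n+1}.
\end{equation}
The map $(H^x_n)^{-1}H^x$ moves points by at most $\sum_{m>n}1/Q_m\le4/(3Q_{n+1})$. Together with the second part of \eqref{big}, this gives
\begin{equation}\label{tail}
|H^x(I)|\asymp|H^x_n(I)|\qquad\text{for all arcs with }|I|\ge4/Q_{n+1}.
\end{equation}
Below, $G_t=H^yR_t(H^x)^{-1}$ denotes the conjugacies from $T^x$ to $T^y$.

\subsection{Proof of Proposition \ref{main}(a)}

Divide $\Sc$ into $|X_n|+1$ arcs of equal length $6\eta$. Index one of them by a symbol $*$ and the others by the points $z\in X_n$. Denote their centers by $c_*$ and $c_z$. Choose smooth functions $b_*,b_z$ with values in $[0,1]$ as follows. The function $b_z$ is supported in its arc and equals $1$ within distance $\eta$ of $c_z$. The function $b_*$ is supported within distance $\eta$ of $c_*$, and $b_*(c_*)=1$. For $x\in X_n$ put
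\[
u_x=3b_*+\sum_{z\in X_n}\varrho_n(x,z)\,b_z .
\]
We claim that $\varrho_\infty(u_x,u_y)=2\varrho_n(x,y)$. The shift $s=0$ gives the upper bound. For the lower bound, consider $u_x-u_y(\cdot+s)$. If $|s|\le\eta$, it equals $\varrho_n(x,y)$ at $c_y$ and $-\varrho_n(x,y)$ at $c_x$. If $|s|>\eta$, it is at least $2$ at $c_*$ and at most $0$ at $c_x$. This proves the claim.

Apply Lemma \ref{conv} to $h_{n,x,Q}(\theta)=\int_0^\theta\pi_{u_x}(Qs)\,ds$. Put $L_n=\log DH_n^x$ and $P_n=\log\pi_{u_{x_n}}$. Then
\[
L_n(\theta)=L_{n-1}(h_n^x\theta)+P_n(Q_n\theta).
\]
By \eqref{big} and \eqref{tail}, these functions form an expansion of $H^x$ along $(Q_n)$. Since $P_n-u_{x_n}$ is constant, Proposition \ref{lip} and Lemma \ref{GH} finish the proof. \qed

\subsection{Proof of Proposition \ref{main}(b): H\"older conjugacy}

Let $X_n=\{0,\dots,n\}$. Fix a smooth $b\ge0$ on $\Sc$ that has integral $1$ and vanishes on $[0,\frac12]$. Define
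\[
h_{n,x,Q}(\theta)=\int_0^\theta\frac{Q^{-K}+b(Qs)}{Q^{-K}+1}\,ds,\qquad K=2^x.
\]
The derivative is at least $\frac12Q^{-K}$, so the norms grow polynomially and Lemma \ref{conv} applies.

Let $I$ be a short arc. Choose $n$ with $4/Q_{n+1}\le|I|<4/Q_n$ and write $Q=Q_n$. Put
\[
B(I)=\int_Ib(Q\theta)\,d\theta,\qquad w_K(I)=-\log\big(Q^{-K}|I|+B(I)\big)\ge\log(Q/8).
\]
By \eqref{big} and \eqref{tail},
\begin{equation}\label{hol}
\big|\log|H^x(I)|+w_K(I)\big|\le\tfrac1{10}\log Q+O(1),\qquad K=2^{x_n}.
\end{equation}
In particular, $-\log|H^x(I)|\asymp w_K(I)$.

If $K\le K'\le CK$, then
\[
Q^{-K'}|I|+B(I)\ge\big(\tfrac12(Q^{-K}|I|+B(I))\big)^C,
\]
so $w_K\le w_{K'}\le C(w_K+\log2)$. Thus $\sup|x_n-y_n|<\infty$ implies $\log|H^x(I)|\asymp\log|H^y(I)|$ for all short arcs. This means that $G_0$ is bi-H\"older.

Conversely, suppose that $x_n-y_n\to+\infty$ along a subsequence. Take $I=[0,1/(2Q_n)]$, for which $B(I)=0$. By \eqref{hol}, for every $t$,
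\[
|H^x(I)|\le CQ_n^{-2^{x_n}},\qquad|H^y(I+t)|\ge C^{-1}Q_n^{-2^{y_n}-2}.
\]
The ratio of the exponents is unbounded, so no $G_t$ is H\"older. If $y_n-x_n$ is unbounded above, the same argument applies to $G_t^{-1}$. \qed

\subsection{Proof of Proposition \ref{main}(b): non-integer regularity}

Let $s=r+\beta$ with an integer $r\ge1$ and $0<\beta<1$. Take $X_n=\{0,\dots,n\}$ and
\[
h_{n,x,Q}(\theta)=\theta+xQ^{-s}\sin2\pi Q\theta .
\]
We choose $Q_n$ so large that $|Dh_n^x-1|\le2^{-n-2}$. Then $\frac12\le DH_n^x\le2$ for all $n$.

Fix $x,y,t$. Put $F_n=H_n^yR_t(H_n^x)^{-1}$ and $W_n=F_n-F_{n-1}$, so that $G_t=R_t+\sum W_n$. Abbreviate $Q=Q_n$, $\Phi=H_{n-1}^y$ and $\Psi=(H_{n-1}^x)^{-1}$, and let
\[
v(\phi)=y_n\sin2\pi(\phi+Qt)-x_n\sin2\pi\phi .
\]
This is a sinusoid of amplitude $a_n=|y_ne^{2\pi iQt}-x_n|\le2n$. In the variable $\phi=Q\theta$, the map $h_n^yR_t(h_n^x)^{-1}$ becomes $\phi+Qt+Q^{1-s}v(\phi)+O(Q^{2-2s})$, with the error bounded in every $C^k$ norm. Taylor's formula for $\Phi$ then gives
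\begin{equation}\label{W}
W_n(z)=Q^{-s}\big(D\Phi(\Psi z+t)\,v(Q\Psi z)+e(z)\big),
\end{equation}
where $\|D^ke\|_\infty=o(Q^k)$ for $0\le k\le r+1$ as $Q\to\infty$, uniformly in $x,y,t$. Taking $Q_n$ large, we obtain $|e|\le1$ and
\begin{equation}\label{Wk}
\|D^kW_n\|_\infty\le C(a_n+1)Q_n^{k-s}\qquad(0\le k\le r+1),
\end{equation}
where $C$ depends only on $r$. We also arrange that $\|D^{r+1}F_{n-1}\|_\infty\le Q_n^{1-\beta}$ for all $x,y,t$.

Suppose that $|x_n-y_n|$ is bounded, and take $t=0$. Then $a_n$ is bounded. By \eqref{Wk}, $G_0$ is $C^r$ and
\[
|D^rG_0(z+\ell)-D^rG_0(z)|\le C'\sum_n\min(Q_n^{-\beta},Q_n^{1-\beta}\ell)\le C''\ell^\beta\qquad(\ell>0).
\]
Since $DG_0\ge\frac14$, we have $G_0\in\cH^s$.

Conversely, suppose that $G_t\in\cH^s$. Let $\Delta$ be the finite difference of order $r+1$ with a step $\ell\le1/Q_n$. Then $\Delta G_t=O(Q_n^{-s})$. The same bound holds for $\Delta F_{n-1}$ by our choice of $Q_n$, and for $\sum_{m>n}W_m$ by \eqref{Wk}. Hence $\Delta W_n=O(Q_n^{-s})$.

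Now choose $z$ with $v(Q\Psi z)=a_n$, and take $\ell=1/(2Q\,D\Psi(z))$. If $Q_n$ was chosen large enough, $v(Q\Psi(z+j\ell))$ is within $1$ of $(-1)^ja_n$ for $0\le j\le r+1$. So \eqref{W} gives $|\Delta W_n(z)|\ge(2^ra_n-C)Q_n^{-s}$. Therefore $a_n$ is bounded, and $a_n\ge|x_n-y_n|$. \qed

\section{Conjugacy of class $C^\infty$}

We use the following case of the Herman--Yoccoz theorem \cite{Y1}. If $\alpha$ has bounded partial quotients and $f\in\cH^k_\alpha$ with $k\ge3$, then $H_f\in\cH^{k-2}$.

\begin{proof}[Proof of Theorem \ref{C}]
For integers $r,K\ge1$, let $U(r,K)$ be the set of $\alpha$ with the following property. Whenever $f\in\cH^{r+3}_\alpha$ and $c\in\cH^{r+3}$ commute and $\nm f_{r+3},\nm c_{r+3}\le K$, there is $j\in\mathbb Z$ with $d_r(c,f^j)<1/K$.

Every irrational $\alpha$ with bounded partial quotients is an interior point of $U(r,K)$. Otherwise there are counterexamples $(f_i,c_i)$ whose rotation numbers tend to $\alpha$. A subsequence converges in $C^{r+2}$ to a commuting pair $(f,c)$ with $f\in\cH^{r+2}_\alpha$. Then $H_f\in\cH^r$ and $c=H_fR_tH_f^{-1}$ for some $t$. Choosing $j\alpha$ close to $t$ gives $d_r(c,f^j)<1/K$. This inequality persists for $(f_i,c_i)$ with $i$ large, a contradiction.

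The irrational numbers interior to all the sets $U(r,K)$ thus form a dense $G_\delta$ set. For such an $\alpha$ and $f\in\cH^\infty_\alpha$, every $C^{r+3}$ diffeomorphism commuting with $f$ is a $C^r$ limit of iterates of $f$.

Suppose that $G^{(r)}\in\cH^{r+3}$ conjugates $f$ to $g$, for each $r\ge1$. Then $(G^{(r+1)})^{-1}G^{(r)}$ commutes with $f$. Inductively, we can therefore replace $G^{(r+1)}$ by some $G^{(r+1)}f^j$ so that $d_r(G^{(r+1)},G^{(r)})\le2^{-r}$. The limit is a $C^\infty$ conjugacy.

Consequently $C^\infty$ conjugacy is the intersection over $r$ of the relations of $C^{r+1/2}$ conjugacy. Each of these is $F_\sigma$, by the compactness argument in Section \ref{strategy}.
\end{proof}

\section{Real-analytic conjugacy}

We identify $\Sc$ with the boundary $\T$ of the unit disc $\mathbb D$. Write $\sigma(z)=1/\bar z$ and $A_r=\{e^{-r}<|z|<e^r\}$. Let $\mathcal K_n$ consist of those $h\in\cH^\omega$ for which $h$ and $h^{-1}$ extend holomorphically to $A_{1/n}$ with values in $\overline{A_1}$. These sets are compact by Montel's theorem, and they exhaust $\cH^\omega$. Analytic conjugacy is the increasing union of the relations
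\[
\mathcal R_n=\{(f,g):hf=gh\text{ for some }h\in\mathcal K_n\},
\]
which are closed in the $C^\infty$ topology. Fix $0<\rho_n<1/(4n)$ with $h(A_{2\rho_n})\subset A_{1/(2n)}$ for all $h\in\mathcal K_n$.

Let $f$ be as in Theorem \ref{D}. Choose $R_0>2R>0$ such that $f^{\pm1}$ are holomorphic and injective on $A_{R_0}$ and map $A_{2R}$ into $A_{R_0}$. Put $U=A_{R/2}$.

\subsection{Construction of the deformations}

The next lemma follows the method of P\'erez-Marco \cite{PM}.

\begin{lemma}\label{cross}
For every $\varepsilon>0$ there is $z\in A_\varepsilon$ with $|z|>1$ whose orbit stays in $\overline{A_R}$ and leaves $\overline U$ in both forward and backward time.
\end{lemma}

\begin{proof}
Call a continuum $K$ \emph{admissible} for $f$ if $\T\subset K\subset\overline{A_R}\setminus\mathbb D$ and $f(K)=K$. Let $\Omega$ be the unbounded component of $\C\setminus K$. Let $\psi:\{|w|>1\}\to\Omega$ be the Riemann map with $\psi(\infty)=\infty$ and $\psi'(\infty)>0$. The maps $f^{\pm1}$ permute the bounded components of $\C\setminus K$ other than $\mathbb D$, so they send $\Omega\cap A_{2R}$ into $\Omega$. By reflection, $\psi^{-1}f\psi$ extends to an analytic diffeomorphism $f_K$ of $\T$. By Carath\'eodory's kernel theorem and the maximum principle, $f_K$ and $\psi'(\infty)$ depend continuously on $(f,K)$, where continua carry the Hausdorff metric.

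Choose $t_i\to0$ such that $f_i=e^{2\pi it_i}f$ has Diophantine rotation number. Consider the continua $K$ admissible for $f_i$ such that $(f_i)_K$ has the same rotation number as $f_i$. They form a compact family containing $\T$. Let $K_i$ maximize $\psi'(\infty)$ in this family. The map $(f_i)_{K_i}$ is analytically linearizable \cite{Y1}. If $K_i$ missed the circle $|z|=e^R$, we could add to it the $\psi$-image of a thin invariant annulus. This would keep the rotation number and increase $\psi'(\infty)$. So $K_i$ meets that circle. A limit $K$ of the $K_i$ is admissible for $f$, meets $|z|=e^R$, and $f_K$ has rotation number $\alpha$.

For this $K$, the boundary $\partial\Omega$ meets $\T$. Otherwise the component of the complement of $\overline\Omega\cup\sigma(\overline\Omega)$ containing $\T$ would be an invariant annulus, and its uniformization would linearize $f$.

The nontangential boundary values of $\psi$ satisfy $\psi\circ f_K=f\circ\psi$ almost everywhere. Harmonic measure has full support in $\partial\Omega$. Hence the subsets $\{\psi\in A_\varepsilon\}$ and $\{\psi\notin\overline U\}$ of $\T$ have positive measure. The map $f_K$ is ergodic for Lebesgue measure, hence conservative. So almost every $w$ in the first set visits the second in both time directions. Take $z=\psi(w)$. It is not on $\T$, because $\T$ is invariant.
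\end{proof}

Consider the quasiconformal maps of the sphere that fix $0,1,\infty$, commute with $\sigma$, and have Beltrami coefficient bounded by $\frac12$. They are equicontinuous, so there is $\varepsilon_n>0$ such that all of them map $A_{\varepsilon_n}$ into $A_{\rho_n}$.

We choose disjoint \emph{tubes} $T_n$ inductively. Take a point $z\in A_{\varepsilon_n}\cap U$ from Lemma \ref{cross} that is closer to $\T$ than all earlier tubes. Let $[a_n,b_n]\ni0$ be the maximal interval of times $j$ with $f^j(z)\in\overline U$. For a small closed disc $B_n\subset A_{\varepsilon_n}$ around $z$, put
\[
T_n=\bigcup_{a_n\le j\le b_n}f^j(B_n)\subset A_{2R}\setminus\overline{\mathbb D}.
\]
We take $B_n$ so small that these discs are disjoint and that $f^{a_n-1}(B_n)$ and $f^{b_n+1}(B_n)$ miss $\overline U$. Then
\begin{equation}\label{sat}
w\in T_n\iff f(w)\in T_n\qquad\text{whenever }w,f(w)\in\overline U .
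\end{equation}
By \eqref{sat} for the earlier tubes, the orbit segment of $z$ avoids them. So we can make $T_n$ disjoint from them.

Let $\xi$ be a smooth Beltrami coefficient vanishing outside $B_n$. Transport it by $f$ along $T_n$, and then by $\sigma$ to $\sigma(T_n)$, and call the result $\hat\xi$. Let $X_n$ be the Polish space of those $\xi$ with $\|\hat\xi\|_{C^n}<2^{-n-1}$, in the $C^\infty$ topology. For $x\in X=\prod X_n$, the sum $\mu_x=\sum_n\hat x_n$ is smooth. By \eqref{sat} it is $f$-invariant on $U\cap f^{-1}(U)$.

Let $\varphi_x$ be the solution of the Beltrami equation for $\mu_x$ that fixes $0,1,\infty$ \cite{AB}. It is a $C^\infty$ diffeomorphism, commutes with $\sigma$, and depends continuously on $x$ in the uniform topology. The maps
\[
f_x=\varphi_xf\varphi_x^{-1}
\]
are holomorphic on a common annulus around $\T$. So they lie in $\cH^\omega_\alpha$, depend continuously on $x$, and are $C^\infty$-conjugate to $f$. If $x_n=y_n$ for all large $n$, then $\mu_x=\mu_y$ near $\T$. In that case $\varphi_y\varphi_x^{-1}$ is an analytic conjugacy from $f_x$ to $f_y$.

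\subsection{Singularities of symmetries}

To rule out other conjugacies we must control the centralizer, which may be uncountable. We only use that it is abelian.

Fix $g\in\cH^\omega_\alpha$ and an annulus $A=A_\rho$. A \emph{$g$-sequence} is a sequence of continuous maps $b_i:A\to\C$ such that:
\begin{itemize}
\item $b_i\to\id$ uniformly, and $b_i|_\T$ is a circle diffeomorphism commuting with $g$;
\item there is a finite \emph{exceptional set} $S\subset\C\setminus\T$ such that, for each neighborhood $N$ of $S$, the map $b_i$ is holomorphic on $A\setminus\overline N$ for all large $i$.
\end{itemize}
A point $p\in A$ is \emph{singular} for $(b_i)$ if, for every small closed disc $D$ centered at $p$, the restriction $b_i|_{\partial D}$ has no holomorphic extension to $D$ for all large $i$. Singular points belong to $S$.

\begin{lemma}\label{count}
Only countably many points of $A$ are singular for some $g$-sequence.
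\end{lemma}

\begin{proof}
We may assume that some $g$-sequence $(a_i)$, with exceptional set $S$, has a singular point. For large $i$, choose connected open sets $O_i\supset\T$ on which $a_i$ is holomorphic, such that each compact subset of $A\setminus S$ eventually lies in $O_i$. Since there is a singular point, $a_i|_{O_i}$ is not the identity for large $i$. So its set $Z_i$ of fixed points is countable. We show that all singular points of all $g$-sequences lie in $S\cup\bigcup_i Z_i$.

Suppose that $p$ lies outside this set and is singular for $(b_j)$, with exceptional set $S'$. Choose a closed disc $D\subset A$ centered at $p$ with $D\cap(S\cup S')=\{p\}$. Choose a continuum $\Gamma\subset A\setminus(S\cup S')$ containing $\T$ and $\partial D$. Fix $a=a_i$ with $i$ so large that $\Gamma\cup D\subset O_i$, the map $a$ is injective near $D$, and
\[
a(\Gamma\cup D)\subset A,\qquad a(\Gamma)\cap S'=\emptyset,\qquad a(D)\cap S'\subset\{p\}.
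\]
Since $a(p)\ne p$, there is a small disc $D'\subset D$ centered at $p$ with $p\notin a(D')$. Add to $\Gamma$ the circle $\partial D'$ and a radial segment from $\partial D'$ to $\partial D$ whose $a$-image avoids $p$.

For large $j$, the map $a\circ b_j$ is holomorphic near $\Gamma$, and $b_j\circ a$ is holomorphic near $\Gamma\cup D'$. They agree on $\T$, because the centralizer of $g$ is abelian. Hence they agree on $\Gamma$. So $b_j=a^{-1}\circ b_j\circ a$ on $\partial D'$, where $a^{-1}$ is the local inverse. The right side is holomorphic on $D'$ for large $j$, a contradiction.
\end{proof}

\begin{lemma}\label{nd}
Fix $n$, $g'\in\cH^\omega$, and all coordinates of $x\in X$ except the $n$-th. The set of $x_n\in X_n$ with $(f_x,g')\in\mathcal R_n$ has empty interior.
\end{lemma}

\begin{proof}
Suppose that $x_n$ is an interior point. Put $g=f_x$ and $A=A_{\rho_n}$. We show that every $p\in\varphi_x(\operatorname{int}B_n)\subset A$ is singular for some $g$-sequence. This contradicts Lemma \ref{count}.

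Let $\chi$ be a smooth function that vanishes near $0$ and equals $1$ outside $\mathbb D$. For integers $m\ge1$ put
\[
J_m(z)=z+c_m\frac{\chi(m(z-p))}{z-p},
\]
with $c_m\ne0$ so small that $J_m\to\id$ in $C^\infty$. For large $m$, define $x^m\in X$ by replacing $x_n$ with the Beltrami coefficient of $J_m\circ\varphi_x$ on $B_n$. This changes $x_n$ only near $\varphi_x^{-1}(p)$, and $x^m\to x$.

The maps $\zeta_m=\varphi_{x^m}\varphi_x^{-1}$ tend to the identity and conjugate $g$ to $f_{x^m}$ on $\T$. They are holomorphic outside shrinking neighborhoods of the finite set consisting of the points $\varphi_xf^j\varphi_x^{-1}(p)$, $a_n\le j\le b_n$, and their mirror images.

By assumption, for large $m$ some $h_m\in\mathcal K_n$ conjugates $f_{x^m}$ to $g'$. Pass to a subsequence with $h_m\to h\in\mathcal K_n$. Then $h$ conjugates $g$ to $g'$. By the choice of $\rho_n$, the maps $b_m=h^{-1}h_m\zeta_m$ form a $g$-sequence on $A$.

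On a fixed neighborhood of $p$ we have $b_m=v_m\circ J_m$, where $v_m$ is holomorphic and tends to the identity. Suppose that $b_m|_{\partial D}$ extends holomorphically to a small disc $D$ centered at $p$, with $m$ large. The extension is close to the identity by the maximum principle, so we can compose it with $v_m^{-1}$. This extends $J_m|_{\partial D}=z+c_m/(z-p)$ holomorphically to $D$, which is impossible. So $p$ is singular.
\end{proof}

\subsection{Proof of Theorem \ref{D}}

We construct continuous maps $\vartheta_n:\{0,1\}^\N\to X_n$ such that $\Theta(\mathbf a)=(\vartheta_n(a_n))_n$ satisfies
\begin{equation}\label{fus}
a_n\ne b_n\ \Longrightarrow\ (f_{\Theta(\mathbf a)},f_{\Theta(\mathbf b)})\notin\mathcal R_n .
\end{equation}

At stage $m$ we choose nonempty open sets $V_n(u)\subset X_n$ for $n\le m$ and binary words $u$ of length $m$. We also choose one nonempty open set $V_n\subset X_n$ for each $n>m$. Each set is contained in its predecessor from the previous stage. For $n\le m$, we require that its closure is contained there and that its diameter, in a fixed complete metric, is below $1/m$. For a tuple of words $\mathbf u=(u_1,\dots,u_m)$ put
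\[
V(\mathbf u)=\prod_{n\le m}V_n(u_n)\times\prod_{n>m}V_n .
\]
Finally, we require that $(f_x,f_y)\notin\mathcal R_n$ whenever $n\le m$, $u_n\ne v_n$, $x\in V(\mathbf u)$ and $y\in V(\mathbf v)$.

To achieve this, start with any sets meeting the other requirements and treat the finitely many triples $(\mathbf u,\mathbf v,n)$ in turn. Pick $x\in V(\mathbf u)$ and $y\in V(\mathbf v)$ that agree in every coordinate where the same set is used. By Lemma \ref{nd} we can move $x_n$ within $V_n(u_n)$ so that $(f_x,f_y)\notin\mathcal R_n$. This is an open condition, so we can shrink the sets around the coordinates of $x$ and $y$ to secure it. Shrinking preserves all earlier requirements.

Let $\vartheta_n(a)$ be the unique point in the intersection of the sets $V_n(u)$ over the initial words $u$ of $a$. These maps are continuous and satisfy \eqref{fus}.

If $a_n=b_n$ for all large $n$, then $f_{\Theta(\mathbf a)}$ and $f_{\Theta(\mathbf b)}$ are analytically conjugate. Otherwise \eqref{fus} applies for infinitely many $n$, and they are not. So $\mathbf a\mapsto f_{\Theta(\mathbf a)}$ is a continuous reduction of $E_1$. The last assertion of the theorem follows from \cite{Y3} and the Kechris--Louveau theorem. \qed

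\section{Higher rank actions}\label{rank}

A vector $(\alpha_1,\dots,\alpha_d)$ is \emph{simultaneously Diophantine} if there are $\gamma,\tau>0$ with $\max_i\operatorname{dist}(Q\alpha_i,\mathbb Z)\ge\gamma Q^{-\tau}$ for all $Q\ge1$. Fayad and Khanin \cite{FK} proved that commuting $C^\infty$ circle diffeomorphisms with such rotation numbers are simultaneously $C^\infty$-conjugate to rotations. For free actions, we determine the complexity in the opposite case.

\begin{maintheorem}
Let $1,\alpha_1,\dots,\alpha_d$ be rationally independent, and suppose that $(\alpha_1,\dots,\alpha_d)$ is not simultaneously Diophantine. Then both conclusions of Theorem \ref{A} hold on the space of $C^\infty$ actions of $\mathbb Z^d$ on the circle with this rotation vector.
\end{maintheorem}

\begin{proof}
By \eqref{Gt}, the generators of such an action are $HR_{\alpha_i}H^{-1}$ for a single homeomorphism $H$. So every conjugacy between the first generators of two actions conjugates the actions. This gives the upper bounds.

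For every $N$ there are arbitrarily large $Q$ with $\max_i\operatorname{dist}(Q\alpha_i,\mathbb Z)<Q^{-N}$. If we choose the $Q_n$ in Lemma \ref{conv} among these, its proof shows that all the maps $H^xR_{\alpha_i}(H^x)^{-1}$ are $C^\infty$ and depend continuously on $x$. The reductions of Section \ref{red} therefore give the lower bounds.
\end{proof}

\end{document}
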